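\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\q}{\boldsymbol{q}}
\newcommand{\qb}{\bar{\boldsymbol{q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\adj}{adj}

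\begin{document}

\title[Long-time behaviour of the periodic VNSE]
{Asymptotic almost periodicity for the periodic Nonlinear Vector
Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behaviour of spatially periodic solutions of
the focusing $n$-component Nonlinear Vector Schr\"odinger equation
(Manakov system). Every solution with real-analytic initial data
converges, in all Sobolev norms, to an almost periodic solution as
$t\to+\infty$, and likewise as $t\to-\infty$. No smallness or genericity
is assumed. The same holds in the $L^2$ norm for an explicit open dense
set of data in $H^s$, $s>0$, and the generic solution is itself almost
periodic. The spectral curve may have infinite genus and arbitrary
singularities. We linearize the flow in terms of a unitary character of
its upper half, together with a point of a Grassmannian at each
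singularity. This also identifies the invariant tori and gives the
phase shift along the orbits homoclinic to them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Light in an optical fibre carries a polarization, and the basic
integrable model for its envelope is the Vector Nonlinear Schr\"odinger
equation (VNSE). Two kinds of spatially periodic solutions of this
equation are known explicitly. There are $\theta$-functional solutions,
which are quasi-periodic in time, and there are homoclinic solutions,
which leave an unstable wave and come back to it. The purpose of this
article is to show that these two kinds of behaviour, extended to
infinitely many degrees of freedom, account for all real-analytic
periodic solutions and for most of the non-smooth ones.

We consider the focusing equation with any number $n$ of components,
\begin{equation}\label{vnse}
\ii\q_t+\q_{xx}+2|\q|^2\q=0,\qquad \q=(q_1,\dots,q_n)^T,\quad x\in\R/\Z .
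\end{equation}
For $n=2$ this is the system of Manakov \cite{Ma}. It is the
compatibility condition of
\begin{equation}\label{lax}
\phi_x=M\phi,\qquad \phi_t=B\phi,
\end{equation}
where
\begin{gather*}
M=\ii zJ+Q,\qquad B=2\ii z^2J+2zQ+\ii JQ^2-\ii JQ_x,\\
J=\begin{pmatrix}-1&0\\0&1_n\end{pmatrix},\qquad
Q=\begin{pmatrix}0&\q^T\\-\qb&0\end{pmatrix}.
\end{gather*}
The equation is invariant under $\q\mapsto u\q$, $u\in U(n)$, and it
conserves the coherency matrix
\[
G=\int_0^1\qb\,\q^T\,dx .
\]

The $\theta$-functional solutions of (\ref{vnse}) go back to
\cite{Kr,AHH}. Elgin, Enolski and Its \cite{EEI} made them effective for
$n=2$, and suggested that they should help in understanding the
instabilities and homoclinic orbits studied in \cite{FMMW,FSW,WF}. A
general periodic solution has a spectral curve of infinite genus. Almost
periodicity in time was proved for the KdV equation in \cite{MT}, and it
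holds for the scalar defocusing equation \cite{GK}. For the scalar
focusing equation, homoclinic orbits were analysed in \cite{LM}, and
Kappeler and Topalov \cite{KT} proved almost periodicity near potentials
with simple periodic spectrum. Schmidt \cite{Sch} described the focusing
isospectral sets of smooth potentials, including singular ones, for Lax
operators whose leading coefficient has distinct eigenvalues.

These results do not cover $n\ge2$. The matrix $J$ then has a multiple
eigenvalue, so that $n$ sheets of the curve merge at infinity, and they
may do so to any order. The spectral theory of the defocusing Manakov
operator was developed recently by Korotyaev \cite{Ko}. We know of no
earlier description of the long-time behaviour of general periodic
solutions of (\ref{vnse}) with $n\ge2$.

Our main result, Theorem \ref{main}, contains the following statement.

\medskip
\noindent{\it Let $\q(0)$ be real-analytic, or let $\q(0)\in H^s$,
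$s>0$, and let $G$ have simple eigenvalues. Then there are unique
solutions $\q_+$ and $\q_-$ of (\ref{vnse}), almost periodic in time,
such that
\[
\|\q(t)-\q_\pm(t)\|_{L^2}\longrightarrow0\qquad\text{as}\quad t\to\pm\infty .
\]
In the analytic case the convergence holds in every Sobolev norm.}
\medskip

The known homoclinic solutions show that $\q$ itself need not be almost
periodic. We prove that it is so for generic data (Corollary
\ref{generic}), and we describe the invariant tori and the homoclinic
orbits (Theorems \ref{torus} and \ref{homoclinic}). For data in $L^2$ we
obtain the result modulo $U(n)$, under a weak condition on the curve.

The proof uses neither $\theta$-functions nor a localization of the
branch points. In the focusing case the inverse monodromy matrix is, up
to a scalar factor, an inner function in the upper half-plane. We
normalize its eigenvector to have unit length over the real axis. This
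makes the eigenvector multivalued, and its multipliers turn out to be
angle variables. At a singular point of the curve the components of the
eigenvector span a module, which moves by a linear flow on a
Grassmannian. These data determine the potential, and a compactness
argument transfers their asymptotics to the solution.

The use of characters as angle variables comes from Widom \cite{Wi} and
Sodin and Yuditskii \cite{SY}; see \cite{EVY} for its application to the
KdV flows. The link between matrix inner functions and bordered surfaces
is familiar in operator theory \cite{AD,AM,AKM}. The description of
modules at a singularity by points of a Grassmannian is taken from the
theory of compactified Jacobians \cite{Re}.

By a solution we mean an orbit of Bourgain's flow \cite{Bo}, whose
construction applies to (\ref{vnse}) without change. This flow is
globally defined on $L^2$ and preserves smoothness, and solutions depend
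continuously on the data, uniformly on bounded time intervals. Almost
periodicity is understood in the sense of Bohr. We write $N=n+1$ and
$\C_+=\{\Im z>0\}$, and $\dagger$ denotes the conjugate transpose.

\section{Zero-curvature representation and monodromy}

For $\q\in L^2$ let $F(x,z)$ solve $F_x=MF$, $F(0,z)=1$, and put
\[
\Theta(z)=\Theta(z;\q)=\ee^{\ii z}F(1,z)^{-1},\qquad
\Pi_0=\tfrac12(1-J),\quad \Pi_1=\tfrac12(1+J).
\]
Replacing $\q$ by $u\q$, $u\in U(n)$, conjugates $\Theta$ by
$\diag(1,\bar u)$. The following facts are standard.

\begin{lemma}\label{mono}
The matrix $\Theta$ is entire, unitary on $\R$ and contractive in
$\C_+$. Moreover $\det\Theta=\ee^{2\ii z}$, and $\Theta(\ii y)\to\Pi_1$
as $y\to+\infty$. The map $\q\mapsto\Theta$ is injective, and it takes
weakly convergent sequences to locally uniformly convergent ones.
\end{lemma}

\begin{proof}
The first assertions follow from $Q^\dagger=-Q$ and $\tr Q=0$. The
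contraction $E=\ee^{\ii zx}F$ solves $E_x=(2\ii z\Pi_1+Q)E$. Let
$z=\ii y\to\ii\infty$ and $x>0$. Duhamel's formula gives $\Pi_1E\to0$,
and then $\Pi_0E\to\Pi_0$, since $\Pi_0Q=Q\Pi_1$. In the same way
$\ee^{\ii z(1-x)}F(x)F(1)^{-1}\to\Pi_1$ for $x<1$.

Suppose that two potentials have the same $\Theta$. Fix $0<x<1$ and put
$R=\widetilde F(x)F(x)^{-1}$. Then $RW=\widetilde W$, where
\[
W=\ee^{\ii zx}F(x)\Pi_0+\ee^{\ii z(1-x)}F(x)F(1)^{-1}\Pi_1 ,
\]
and hence $R(\ii y)\to1$. The matrices $R^{\pm1}$ are entire of
exponential type and unitary on $\R$, and $R(\bar z)^\dagger=R(z)^{-1}$.
By the Phragm\'en--Lindel\"of principle they are bounded. So $R=1$ and
the potentials coincide.

Finally, along a weakly convergent sequence the functions $F(\cdot,z)$
are bounded in $H^1$, locally uniformly in $z$. One can therefore pass
to the limit in the integral equation for $F$.
\end{proof}

Let a periodic row vector $r\in H^1$ solve the Riccati equation
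\begin{equation}\label{ric}
r_x+2\ii zr=\q^T+(r\qb)\,r .
\end{equation}
Then $\phi=\ee^{\ii zx}\binom{r\eta}{\eta}$ solves $\phi_x=M\phi$
whenever
\begin{equation}\label{eta}
\eta_x=A\eta,\qquad A=-\qb\,r .
\end{equation}
Let $\Xi(z)$ be the $n\times n$ monodromy matrix of (\ref{eta}), with
eigenvalues $\xi_j$. The space
$V(z)=\{\binom{r(0)\eta}{\eta}:\eta\in\C^n\}$ is invariant under
$\Theta(z)$. The eigenvalues of $\Theta(z)$ are
\begin{equation}\label{mus}
\mu_0=\ee^{2\ii z}\det\Xi,\qquad \mu_j=\xi_j^{-1},\quad j=1,\dots,n,
\end{equation}
and the last $n$ of them belong to $V(z)$. Denote by $\Sigma$ the sector
$\pi/3\le\arg z\le2\pi/3$.

\begin{lemma}\label{sector}
For large $z\in\Sigma$ equation (\ref{ric}) has a periodic solution with
\begin{equation}\label{rest}
\|r\|_{L^\infty}=O(|z|^{-1/2}),\quad \|r\|_{L^2}=O(|z|^{-1}),\quad
\|r_x\|_{L^2}=o(1),
\end{equation}
and
\begin{equation}\label{xias}
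\Xi(z)=1-\frac{G+o(1)}{2\ii z}.
\end{equation}
The estimates are uniform for $\q$ in compact subsets of $L^2$.
\end{lemma}

\begin{proof}
Let $\cR=(\partial_x+2\ii z)^{-1}$ on periodic functions. In $\Sigma$ we
have $|z+\pi k|\ge c(|z|+|k|)$ for $k\in\Z$. Hence $\cR$ has norm
$O(|z|^{-1})$ on $L^2$ and norm $O(|z|^{-1/2})$ from $L^2$ to
$L^\infty$. The operators $\partial_x\cR$ are uniformly bounded on $L^2$
and tend to zero strongly. The map $r\mapsto\cR[\q^T+(r\qb)r]$ is
therefore a contraction of a ball of radius $C|z|^{-1/2}$ in $L^\infty$.
At its fixed point $\|(r\qb)r\|_{L^2}=O(|z|^{-1})$, which gives
(\ref{rest}). By (\ref{ric}), $2\ii zr\to\q^T$ in $L^2$, and
(\ref{xias}) follows.
\end{proof}

The matrix $B$ has no pointwise meaning for $\q\in L^2$. Nevertheless
the second equation in (\ref{lax}) can be solved.

\begin{lemma}\label{time}
For every solution $\q(t)$ in $L^2$ there is a matrix $T(z,t)$, entire
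in $z$ and unitary for real $z$, such that
$\det T=\ee^{2\ii(n-1)z^2t}$ and
\begin{gather}
\Theta(z;\q(t))=T(z,t)\,\Theta(z;\q(0))\,T(z,t)^{-1},\label{conj}\\
\|T(z,t)^{\pm1}\|\le C\ee^{C|t|(1+|z|^2)}.\label{growth}
\end{gather}
For fixed $t$ and $z\to\infty$ in $\Sigma$, uniformly over unit vectors
$v$ in the space $V(z)$ of $\q(0)$,
\begin{equation}\label{tas}
\ee^{-2\ii z^2t}\,T(z,t)v=v+o(1).
\end{equation}
\end{lemma}

\begin{proof}
For a smooth solution define $T$ by $T_t=B|_{x=0}T$, $T(z,0)=1$. Then
$FT$ solves both equations (\ref{lax}), and the algebraic assertions
follow.

Let $|z|\le\rho$, $\rho\ge1$. Take $\varepsilon=c/\rho$, with $c$
depending only on a bound for $\|\q\|_{L^2}$, so that $\|F-1\|\le1/2$ on
$[0,\varepsilon]$. Choose $0\le\chi\in C_c^\infty(0,\varepsilon)$ with
$\int\chi=1$, $\chi\le C/\varepsilon$ and $|\chi'|\le C/\varepsilon^2$.
Put $K=\int\chi F\,dx$, so that $\|K^{\pm1}\|\le2$. Then
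\begin{equation}\label{kt}
(KT)_t=LK^{-1}(KT),
\end{equation}
where, after an integration by parts,
\[
L=\int\chi BF\,dx
=\int\big[\chi(2\ii z^2J+2zQ+\ii JQ^2+\ii JQM)+\ii\chi'JQ\big]F\,dx .
\]
We have $\|L\|\le C\rho^2$, which gives (\ref{growth}). Both $K$ and $L$
depend continuously on $\q\in L^2$. So when an $L^2$ solution is
approximated by smooth ones, (\ref{kt}) shows that the matrices $T$
converge locally uniformly. The limit defines $T$ in general.

It is now enough to prove (\ref{tas}) uniformly for smooth solutions
which stay in a compact subset of $L^2$ up to time $t$. By (\ref{mus}),
$V(z)$ is the spectral subspace of the eigenvalues close to $1$, so it
is transported by $T$. Thus
$FTv=\ee^{\ii zx+2\ii z^2t}\binom{r\eta}{\eta}$, where $\eta_x=A\eta$
and
\[
\eta_t=\big[(\ii\qb_x-2z\qb)r-\ii\qb\,\q^T\big]\eta .
\]
Eliminating $zr$ by means of (\ref{ric}) we get
\[
\eta_t=-\ii(A\eta)_x+2\ii(A^2-\qb\,r_x)\eta .
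\]
By (\ref{rest}) the $L^1$ norms of $A$, $A^2$ and $\qb r_x$ tend to
zero. Take now a fixed $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$,
and put $m(t)=\int\chi\eta\,dx$. The equation in $x$ gives
$\eta=m+o(|m|)$ on $[0,1]$. The equation in $t$, integrated against
$\chi$, then gives $|m_t|=o(|m|)$. This proves (\ref{tas}).
\end{proof}

\section{The spectral curve}

If the components of $\q(0)$ are linearly dependent, a rotation in
$U(n)$ makes some of them vanish for all $t$, and they can be dropped.
From now on we fix an initial datum with linearly independent
components, that is, with $G>0$. Its spectral curve is
\begin{equation}\label{curve}
f(z,\mu)=\det(\mu-\Theta(z))=0 .
\end{equation}
Let $\Iso$ be the set of all potentials in $L^2$ with the same $f$.

\begin{lemma}\label{compact}
The set $\Iso$ is invariant under the flow, and it is compact and
Lyapunov stable in $L^2$.
\end{lemma}

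\begin{proof}
Invariance follows from (\ref{conj}). By (\ref{mus}) and (\ref{xias}),
$f$ determines $\tr G=\|\q\|_{L^2}^2$. By Lemma \ref{mono} a weak limit
of points of $\Iso$ lies in $\Iso$. It has the same norm, so the
convergence is strong. The same argument applies to $\q_k(t_k)$, for
arbitrary $t_k$, whenever $\q_k(0)$ tends to a point of $\Iso$. This
gives stability.
\end{proof}

Let $X$ be the normalization of the part of the curve (\ref{curve}) that
lies over $\C_+$, and let $\Delta(z)=\prod_{j<k}(\mu_j-\mu_k)^2$ be the
discriminant.

\begin{lemma}\label{connected}
The surface $X$ is connected and $\Delta\not\equiv0$.
\end{lemma}

\begin{proof}
For large $z\in\Sigma$ the root $\mu_0$ is simple. So it lies on a
single component of the curve, and that component is not multiple.
Suppose that there is another component, and let $m(z)$ be the product
of the values of $\mu$ on it over $z$. By Lemma \ref{mono} the harmonic
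function $-\log|m|$ lies between $0$ and $2\Im z$. It is therefore a
multiple of $\Im z$. But (\ref{xias}) and $G>0$ give
$-\log|m(\ii y)|\sim c/y$ with $c>0$, a contradiction.
\end{proof}

Thus $z:X\to\C_+$ is a proper $N$-sheeted covering. We denote the points
over $z$ by $P_0,\dots,P_n$. The function $\Delta$ is entire and is
bounded in $\C_+$, so that its canonical factorization \cite{Ga} reads
\begin{equation}\label{fact}
\Delta(z)=\ee^{\ii az}\beta(z)\Delta_{\rm out}(z),\qquad a\ge0 .
\end{equation}
Here $\Delta_{\rm out}$ is outer and $\beta$ is the Blaschke product
formed with the zeros of $\Delta$ in $\C_+$. The set $Z$ of these zeros
has no finite limit point. Hence $|\beta|\to1$ at every point of $\R$.

\begin{definition}
The curve is \emph{admissible} if $a=0$. It is \emph{regular at
infinity} if, in addition, for some $\delta>0$
\begin{equation}\label{reg}
-\log|\beta(\ii y)|=O(y^{-\delta}),\qquad y\to+\infty .
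\end{equation}
\end{definition}

Admissibility can fail only if $\Delta(\ii y)$ decays exponentially.
Neither condition restricts the type of the singularities of the curve.

\begin{theorem}\label{criteria}
\begin{itemize}
\item[(i)] If $\q\in L^2$ and $G$ has simple eigenvalues, the curve is
admissible.
\item[(ii)] If, moreover, $\q\in H^s$ with $s>0$, the curve is regular
at infinity.
\item[(iii)] If $\q$ is real-analytic, the curve is regular at infinity,
whatever the multiplicities of the eigenvalues of $G$.
\end{itemize}
\end{theorem}

\begin{proof}
In case (i), formulae (\ref{mus}) and (\ref{xias}) give
$\Delta(\ii y)\sim cy^{-n(n-1)}$ with $c\ne0$. Statements (ii) and (iii)
need estimates on the real axis, which are given in the Appendix.
\end{proof}

\section{Eigenvectors and Integrals}

Throughout this section the curve is admissible.

\subsection{Green potentials}
We use three classical facts (see \cite{Ts}). A subharmonic function
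that is bounded above is a harmonic function minus the Green potential
of its Riesz measure. A subharmonic function that lies below a Green
potential is non-positive. A Green potential on the disc has radial
limit zero almost everywhere (Littlewood's theorem). Note that
$-\log|\beta|$ is a Green potential on $\C_+$.

Let $g$ and $g_+$ be the Green functions of $X$ and $\C_+$. Then
\begin{equation}\label{green}
\sum_{j=0}^n g(P_j,P)=g_+(z,z(P)).
\end{equation}
Indeed, each term on the left is at most the right-hand side, by
Lindel\"of's principle. So the difference of the two sides is harmonic
and tends to zero on $\R\cup\{\infty\}$.

A holomorphic function on the universal cover of $X$, scalar or vector
valued, is called \emph{multiplicative} if the deck transformations
multiply it by constants of modulus one. These constants form its
\emph{character}, an element of the compact group
\[
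\Gamma^*=\mathrm{Hom}(\pi_1(X),U(1)).
\]
Since $\pi_1(X)$ is free, $\Gamma^*$ is a product of at most countably
many circles. Let $b_P$ be a multiplicative function with
$\log|b_P|=-g(\cdot,P)$, and let $\alpha_P$ be its character.

\begin{lemma}\label{pl}
Let $d$ be harmonic on $X$, let $k>0$, and put
\[
w(z)=\max_j|d(P_j)|+k\log|\beta(z)| .
\]
Suppose that $w\le C(1+|z|^2)$, that $w$ is bounded above in $\Sigma$,
and that $\limsup w\le0$ at every real point. Then $d=0$.
\end{lemma}

\begin{proof}
The function $w$ is subharmonic. The two sectors that make up
$\C_+\setminus\Sigma$ have opening $\pi/3$, and $w$ has order less than
$3$. By the Phragm\'en--Lindel\"of principle $w$ is bounded above in
$\C_+$, and hence $w\le0$. So the subharmonic function
$\max_j|d(P_j)|$ lies below a Green potential, and it vanishes.
\end{proof}

\subsection{Normalized eigenvectors}
For a multiplicative function $\psi$ with values in $\C^N$ put
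\[
\Psi(z)=\big(\psi(P_0),\dots,\psi(P_n)\big).
\]
This matrix is defined up to the order of its columns and unimodular
factors in them. The function $(\det\Psi)^2$ is locally holomorphic,
also at the points of $Z$, and has single-valued modulus. So it can be
taken single-valued in $\C_+$.

\begin{definition}
A \emph{normalized eigenvector} of $\q\in\Iso$ is a multiplicative
function $\psi$ such that
\begin{equation}\label{norm}
\Theta\psi=\mu\psi,\qquad |\psi|\le1,\qquad |\det\Psi|\ge|\beta| .
\end{equation}
We denote by $\cY$ the set of all such pairs $(\q,\psi)$. Convergence in
$\cY$ means convergence of $\q$ in $L^2$ and locally uniform convergence
of $\psi$ on the universal cover.
\end{definition}

By Lemma \ref{compact} and Montel's theorem, $\cY$ is a compact
metrizable space. From Hadamard's inequality we get
\begin{equation}\label{had}
|\beta|\le|\det\Psi|\le|\psi(P_j)|\le1,\qquad \|\Psi^{-1}\|\le C/|\beta| .
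\end{equation}
Moreover
\begin{equation}\label{bdry}
\Psi^\dagger\Psi\to1\quad\text{at every real point},
\end{equation}
because this positive matrix has trace at most $N$ and its determinant
tends to $1$.

\begin{lemma}\label{exist}
Every $\q\in\Iso$ has a normalized eigenvector $\psi_{\q}$ without
zeros. It is unique up to a constant of modulus one, and
$-\log|\psi_{\q}|$ is a Green potential on $X$.
\end{lemma}

\begin{proof}
Let $v$ be a column of $\adj(\mu-\Theta(z))$ that does not vanish
identically on $X$. The function $\log|v|$ is subharmonic and bounded
above. Its Riesz measure consists of integer masses at the zeros of $v$
and of a smooth part. Let $p$ be the Green potential of the smooth part.
Then $\log|v|+p=\log|c|$ for a scalar multiplicative function $c$. The
eigenvector $\psi=v/c$ has no zeros, and $\log|\psi|=-p\le0$.

By (\ref{green}), $\sum_jp(P_j)$ is a Green potential on $\C_+$. At a
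real point with $\Delta\ne0$ the eigenlines of $\Theta$ are orthogonal,
so that $|\det\Psi|/\prod_j|\psi(P_j)|\to1$ there. Littlewood's theorem
now shows that $(\det\Psi)^2$ is an inner function.

Next write $\adj(\mu-\Theta)=\psi\varphi$, where $\varphi$ is a
multiplicative row vector. Since $\log|\varphi|\le C+p$, we have
$\log|\varphi|\le C$. For $z\notin Z$ the product
$\varphi(P_j)\psi(P_k)$ vanishes if $j\ne k$, and equals $f_\mu(P_j)$ if
$j=k$. Taking the determinant gives
\[
|\Delta|\le C|\det\Psi| .
\]
So the inner function $(\det\Psi)^2$ divides the inner factor of
$\Delta^2$. By admissibility this factor is $\beta^2$, which proves
(\ref{norm}).

If $\psi'$ is another normalized eigenvector without zeros, then
$d=\log|\psi'|-\log|\psi|$ is harmonic and $|d|\le-\log|\beta|$. By
Lemma \ref{pl}, $d=0$.
\end{proof}

The space $\cY$ may also contain eigenvectors with zeros over $Z$. They
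arise as limits along homoclinic orbits.

\subsection{The Abelian integral of the time flow}
The next theorem supplies a substitute for the integral of the second
kind which governs the time dependence in \cite{EEI}.

\begin{theorem}\label{omega}
There is a holomorphic function $\Omega$ on the universal cover of $X$,
with $h=\Re\Omega$ single-valued on $X$, which has the following
property. For every solution $\q(t)$ in $\Iso$ the function
\begin{equation}\label{psit}
\psi_t=\ee^{-t\Omega}\,T(z,t)\,\psi_{\q(0)}
\end{equation}
is a normalized eigenvector of $\q(t)$ without zeros.
\end{theorem}

\begin{proof}
By (\ref{conj}), $T\psi_{\q(0)}=c\,\psi_{\q(t)}$, where $c$ is a scalar
multiplicative function without zeros. Put $h_{\q,t}=\log|c|$. This is a
harmonic function on $X$, and by (\ref{had})
\begin{equation}\label{hbound}
|h_{\q,t}|\le\log\max(\|T\|,\|T^{-1}\|)-\log|\beta| .
\end{equation}
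For large $z\in\Sigma\setminus Z$ number the points $P_j$ as in
(\ref{mus}). For $j\ge1$ the eigenvector lies in $V(z)$, and (\ref{tas})
gives
\[
|h_{\q,t}(P_j)-t\Re(2\ii z^2)|\le o(1)-\log|\beta| .
\]
Taking determinants, we see that $\sum_{j=0}^nh_{\q,t}(P_j)$ differs
from $\log|\det T|=(n-1)t\Re(2\ii z^2)$ by at most $-\log|\beta|$.
Therefore
\[
|h_{\q,t}(P_0)+t\Re(2\ii z^2)|\le o(1)-N\log|\beta| .
\]

Fix one solution $\q^0$ in $\Iso$ and put $h=h_{\q^0,1}$. In the
difference $d=h_{\q,t}-th$ the quadratic terms cancel. Together with
(\ref{growth}), (\ref{hbound}) and the unitarity of $T$ on $\R$, this
verifies the hypotheses of Lemma \ref{pl} with $k=N(1+|t|)$. Hence
$h_{\q,t}=th$. Choose $\Omega$ with $\Re\Omega=h$. Then
$c\,\ee^{-t\Omega}$ is a constant of modulus one.
\end{proof}

\subsection{Values at infinity}
Suppose now that the curve is regular at infinity. A zero
$e\in Z\cap\Sigma$ would give $|\beta(\ii|e|)|\le c<1$ with an absolute
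constant $c$. By (\ref{reg}) there are thus no large zeros in $\Sigma$.
The surface $X$ has $N$ unramified sheets over the far part of $\Sigma$.
We number them as in (\ref{mus}) and fix their lifts to the universal
cover.

\begin{lemma}\label{infinity}
The limit $\Psi(\infty)=\lim_{y\to+\infty}\Psi(\ii y)$ exists uniformly
on $\cY$ and is unitary. There is a real diagonal matrix $\nu$ such that
for the functions (\ref{psit})
\[
\Psi_t(\infty)=\Psi_0(\infty)\,\ee^{\ii t\nu}.
\]
\end{lemma}

\begin{proof}
On each sheet $\psi$ is holomorphic and bounded by $1$ in the disc
$|z-\ii y|<y/2$, which lies in $\Sigma$. Parseval's identity gives
\[
|\psi(\ii y)|^2+\tfrac14y^2|\psi_z(\ii y)|^2\le1 .
\]
By (\ref{had}) and (\ref{reg}), $|\psi_z(\ii y)|\le Cy^{-1-\delta/2}$
uniformly on $\cY$, which proves convergence. The limit is unitary for
the same reason as in (\ref{bdry}).

Let $j\ge1$. By (\ref{tas}),
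\[
\psi_t(P_j)=\ee^{-t(\Omega(P_j)-2\ii z^2)}\big(\psi_0(P_j)+o(1)\big).
\]
Both vectors have limits of unit length. So the exponential has a
unimodular limit for each $t$. This limit is a measurable character of
$\R$, and hence equals $\ee^{\ii\nu_jt}$. The same argument applies to
\[
\det\Psi_t=\exp\Big\{2\ii(n-1)z^2t-t\sum_j\Omega(P_j)\Big\}\det\Psi_0 .
\]
A unitary matrix is determined by $n$ of its columns and its
determinant, so the assertion holds for $j=0$ as well.
\end{proof}

\section{Long-time behaviour of solutions of the Manakov system}

We attach the following objects to a point $(\q,\psi)\in\cY$.

{\bf 1.} The character $\alpha\in\Gamma^*$ of $\psi$.

{\bf 2.} A module $\Lambda_e$ for each $e\in Z$. Let $\cO_e$ be the ring
of germs of holomorphic functions of $z$ at $e$. Let
$\tO_e=\bigoplus_{z(P)=e}\cO_P$ be the sum of the local rings of $X$
over $e$; it is a free $\cO_e$-module of rank $N$. Fix lifts of these
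points $P$ to the universal cover. The $N$ components of $\psi$ then
become elements of $\tO_e$, and $\Lambda_e$ is the $\cO_e$-module that
they span.

{\bf 3.} The matrix $\Psi(\infty)\in U(N)$, if the curve is regular at
infinity.

Expanding the components of $\psi$ in a basis of $\tO_e$, we obtain
\begin{equation}\label{se}
\Psi(z)=S(z)E(z)
\end{equation}
near $e$. Here $S$ is holomorphic and $E$ is the matrix of values of the
basis at the points $P_j$. Let $m_e$ be the order of $\Delta$ at $e$. By
(\ref{norm}), $\det S$ vanishes at $e$ to order at most $m_e$, so that
$\Lambda_e\supset(z-e)^{m_e}\tO_e$. We may therefore regard $\Lambda_e$
as a point of the Grassmannian $\mathrm{Gr}_e$ of all subspaces of the
finite-dimensional algebra
\[
\mathcal A_e=\tO_e/(z-e)^{m_e}\tO_e .
\]
Since $\mu\psi=\Theta\psi$, we also have $\mu\Lambda_e\subset\Lambda_e$.

Denote the whole collection of data by $\cD(\q,\psi)$. It is a point of
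the compact metrizable space
$\Gamma^*\times\prod_e\mathrm{Gr}_e\times U(N)$, where the last factor
is omitted if the curve is only admissible. The matrix $T$ is
single-valued, holomorphic and invertible. So, by (\ref{psit}) and Lemma
\ref{infinity}, the data of $(\q(t),\psi_t)$ are
\begin{equation}\label{linear}
\begin{gathered}
\alpha_t(\gamma)=\alpha_0(\gamma)\exp\Big\{-t\oint_\gamma d\Omega\Big\},\\
\Lambda_e(t)=\ee^{-t\Omega}\Lambda_e(0),\qquad
\Psi_t(\infty)=\Psi_0(\infty)\ee^{\ii t\nu}.
\end{gathered}
\end{equation}
These formulae define a continuous flow $\sigma_t$ on the whole product
space.

\begin{theorem}\label{main}
Let $\q(t)$ be a solution of (\ref{vnse}) in $L^2$.
\begin{itemize}
\item[(a)] Suppose that the curve is regular at infinity. This is so if
$\q(0)$ is real-analytic, and also if $\q(0)\in H^s$, $s>0$, and $G$ has
simple eigenvalues. Then there are unique solutions $\q_\pm$, almost
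periodic as functions from $\R$ to $L^2$, such that
\[
\lim_{t\to\pm\infty}\|\q(t)-\q_\pm(t)\|_{L^2}=0 .
\]
They lie in $\Iso$. If $\q(0)$ is also smooth, the almost periodicity
and the convergence hold in every $H^k$.
\item[(b)] Suppose that the curve is admissible, which is so whenever
$G$ has simple eigenvalues. Then there are solutions $\q_\pm$ in $\Iso$,
almost periodic as functions from $\R$ to $L^2/U(n)$, such that
\[
\lim_{t\to\pm\infty}\ \min_{u\in U(n)}\|\q(t)-u\q_\pm(t)\|_{L^2}=0 .
\]
In particular the intensity $|\q|^2$ is asymptotically almost periodic
in $L^1$.
\end{itemize}
\end{theorem}

We need two lemmas. The first says that the data determine the
potential.

\begin{lemma}\label{unique}
The map $\cD$ is continuous on $\cY$. If $(\q,\psi)$ and $(\q',\psi')$
have the same character and the same modules, then $\q'=u\q$ for some
$u\in U(n)$. If the curve is regular at infinity, $\cD$ is injective.
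\end{lemma}

\begin{proof}
Continuity of $\alpha$ is clear, and that of $\Psi(\infty)$ follows from
Lemma \ref{infinity}. The codimension of $\Lambda_e$ is the order of
$\det S$ at $e$. By (\ref{norm}), $\det S$ has no other zeros in a disc
about $e$ that does not depend on $\psi$. By Hurwitz's theorem the
codimension is locally constant on $\cY$. In $\mathcal A_e$ the space
$\Lambda_e$ is spanned by finitely many vectors that depend continuously
on $\psi$. Hence it is continuous.

Let the characters and the modules agree, and put $R=\Psi'\Psi^{-1}$,
where corresponding columns are evaluated at the same points of the
universal cover. Since the characters agree, $R$ is single-valued in
$\C_+\setminus Z$. Near $e\in Z$ we have $R=S'S^{-1}$ by (\ref{se}).
Since the modules agree, this matrix is holomorphic and invertible at
$e$.

By (\ref{had}) the subharmonic functions $\log\|R^{\pm1}\|$ do not
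exceed $C-\log|\beta|$, so they are bounded above. By (\ref{bdry}) they
tend to zero at every real point. Hence $\|R^{\pm1}\|\le1$. A
holomorphic function with unitary values is constant, so $R$ is a
constant unitary matrix.

We have $\Theta'=R\Theta R^{-1}$. Letting $z\to\ii\infty$ we see that
$R$ commutes with $\Pi_1$. So it is a scalar multiple of
$\diag(1,\bar u)$ with $u\in U(n)$, and Lemma \ref{mono} gives
$\q'=u\q$. If also $\Psi'(\infty)=\Psi(\infty)$, then $R=1$.
\end{proof}

\begin{lemma}\label{grass}
For every $\Lambda\in\mathrm{Gr}_e$ there are
$\Lambda^\pm\in\mathrm{Gr}_e$ such that the orbits
$\ee^{-t\Omega}\Lambda^\pm$ are quasi-periodic and
\[
\operatorname{dist}(\ee^{-t\Omega}\Lambda,\ee^{-t\Omega}\Lambda^\pm)\to0,
\qquad t\to\pm\infty .
\]
The spaces $\Lambda^\pm$ are invariant under multiplication by the
element $h_e\in\mathcal A_e$ which equals the constant $h(P)$ near each
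point $P$.
\end{lemma}

\begin{proof}
Represent $\Lambda$ by its Pl\"ucker vector $w$ in an exterior power of
$\mathcal A_e$. The flow acts there linearly, as $\ee^{tL}$, and
\[
\ee^{tL}w=\sum_{\lambda,k}\ee^{\lambda t}t^kw_{\lambda,k}.
\]
Among the non-zero terms keep those with the largest $\Re\lambda$, and
among these keep those with the largest $k$. The remaining vectors
$w_{\lambda,k}$ are eigenvectors of $L$ with distinct eigenvalues. Let
$w^+$ be their sum. In projective space the orbit of $w^+$ is
quasi-periodic and is asymptotic to that of $w$ as $t\to+\infty$. It
returns arbitrarily close to its initial point at large times. So $w^+$
lies in the closure of the orbit of $w$, and it represents a subspace
$\Lambda^+$.

The operator induced by $-h_e$ acts as $\Re\lambda$ on the generalized
eigenspace of $L$ with eigenvalue $\lambda$. So $w^+$ is an eigenvector
of it, which means that $h_e\Lambda^+\subset\Lambda^+$. The case
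$t\to-\infty$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sufficient conditions are those of Theorem \ref{criteria}. We treat
$t\to+\infty$. Put $y(t)=(\q(t),\psi_t)\in\cY$ and $d=\cD(y(0))$, so
that $\cD(y(t))=\sigma_td$. Let $d_+$ be obtained from $d$ by replacing
each $\Lambda_e$ by $\Lambda_e^+$. There are countably many factors and
the topology is the product topology. Hence $\sigma_td_+$ is almost
periodic, and
\begin{equation}\label{close}
\operatorname{dist}(\sigma_td,\sigma_td_+)\to0 .
\end{equation}

Choose $t_k\to+\infty$ such that $\sigma_{t_k}d_+\to d_+$ and $\q(t_k)$
converges. Let $\q_+$ be the solution whose initial value is this limit.
For each $t$ we have $\q(t+t_k)\to\q_+(t)$ and
$\sigma_{t+t_k}d\to\sigma_td_+$. By compactness there is
$y_+(t)=(\q_+(t),\psi_t^+)\in\cY$ with $\cD(y_+(t))=\sigma_td_+$.

In case (a), Lemma \ref{unique} shows that $\cD(\q,\psi)\mapsto\q$ is a
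well-defined map on $\cD(\cY)$. In case (b) the same is true with values
in $L^2/U(n)$. Since $\cY$ is compact, this map is uniformly continuous.
It therefore carries the almost periodicity of $\sigma_td_+$ and the
relation (\ref{close}) over to $\q_+$ and $\q$. Uniqueness in (a) holds
because an almost periodic function that tends to zero vanishes
identically.

For smooth data the local conservation laws of (\ref{vnse}) bound every
$H^k$ norm of $\q(t)$ uniformly in $t$, as in the scalar case. Indeed,
the law $\int r_{2k+1}\qb\,dx$, with $r_j$ from (\ref{rec}) below, equals
$\pm\|\partial_x^k\q\|_{L^2}^2$ plus terms of degree at least four. By
the Gagliardo--Nirenberg inequality these terms are subquadratic in
$\|\q\|_{H^k}$ at fixed mass. The bounds pass to $\q_\pm$, and the last
assertion of (a) follows by interpolation.
\end{proof}

We now describe the limiting solutions. In the rest of this section the
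curve is regular at infinity. Write $\alpha(\q)$ for the character of
$\psi_{\q}$. Let $\cT$ be the set of those $\q\in\Iso$ for which all the
modules of $\psi_{\q}$ are full, that is, $\Lambda_e=\tO_e$. Since
$\psi_{\q}$ has no zeros, its module $\Lambda_e$ is full as soon as it
is an ideal of $\tO_e$.

\begin{theorem}\label{torus}
The set $\cT$ is compact and invariant, and all solutions in it are
almost periodic. If $\cT$ is not empty, then $\q\mapsto\alpha(\q)$ is a
homeomorphism of $\cT/U(n)$ onto the torus $\Gamma^*$, and it linearizes
the flow. If the curve is non-singular over $\C_+$, then $\cT=\Iso$.
\end{theorem}

\begin{proof}
Fullness of all modules is a closed condition on $\cY$, and it excludes
zeros of $\psi$. Full modules are fixed by (\ref{linear}), so that
$d_+=d$ in the preceding proof. This gives the first assertion. On a
non-singular curve $\cO_e[\mu]=\tO_e$, so every $\Lambda_e$ is an ideal.
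This gives the last assertion. By Lemma \ref{unique} it remains to show
that $\alpha$ is onto.

We use a dressing transformation \cite{ZS}. Let $\q\in\cT$, and let
$P\in X$ with $\zeta=z(P)\notin Z$. The orthogonal projector $\Pi(x)$
onto $F(x,\zeta)\psi_{\q}(P)$ is periodic. Put
\[
D(x,z)=1-\frac{\zeta-\bar\zeta}{z-\bar\zeta}\,\Pi(x).
\]
The residues of $D(x,z)F(x,z)D(0,z)^{-1}$ at $\zeta$ and $\bar\zeta$
vanish. By Liouville's theorem, applied to its logarithmic derivative in
$x$, it is the fundamental matrix for
$Q'=Q+\ii(\zeta-\bar\zeta)[J,\Pi]$. This defines $\q'\in\Iso$, with the
holomorphic eigenvector
\[
\psi'=D(0,z)\psi_{\q}/b_P .
\]
Since $\|D\|\le1$ in $\C_+$, we have $\log|\psi'|\le g(\cdot,P)$, and
hence $|\psi'|\le1$. By (\ref{green}), $|\det\Psi'|=|\det\Psi|$. So
$\psi'$ is normalized, and its modules are full. Thus $\q'\in\cT$ and
$\alpha(\q')=\alpha(\q)/\alpha_P$.

A closed subsemigroup of a compact group is a group. It is therefore
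enough to show that these $\alpha_P$ generate a dense subgroup of
$\Gamma^*$. By duality we must prove that a cycle $\gamma$ on which they
all equal $1$ is homologous to zero. For such a cycle the function
\[
u(P)=\frac1{2\pi}\oint_\gamma *dg(\cdot,P)
\]
is continuous off $\gamma$ and integer-valued on a dense set, so it is
locally constant. It jumps by $\pm1$ across $\gamma$. By (\ref{green})
it tends to zero as $z(P)$ approaches $\R$. Take a closed disc in
$\C_+$ that contains $z(\gamma)$. Every point outside it can be joined
to $\R$ by a path that avoids it, and such paths lift to $X$. So $u$ has
compact support, and it defines a finite chain with boundary
$\pm\gamma$.
\end{proof}

\begin{cor}\label{generic}
Let $s>0$. For a residual set of data in $H^s$ the solution of
(\ref{vnse}) is almost periodic in $L^2$, and the stable set $\Iso$ is,
modulo $U(n)$, a torus with a linear flow.
\end{cor}

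\begin{proof}
The data for which $G$ is positive and has simple eigenvalues form an
open dense set. So we need only show that the curve is generically
non-singular over $\C_+$. Consider the smooth map
$\mathcal G(\q,z,\mu)=\mu-\Theta(z;\q)$ on $H^s\times\C_+\times\C$. Let
$S_k$ be the manifold of matrices of corank $k$, which has complex
codimension $k^2$. Let $\mathcal N$ be the meagre set of those $\q$ for
which some non-trivial linear combination of the components lies in
$H^{s+1}$. We claim that $\mathcal G$ is transversal to every $S_k$ at
the points with $\q\notin\mathcal N$.

If not, there is a matrix $Y_0\ne0$ with
$Y_0\mathcal G=\mathcal GY_0=0$ and $\Re\tr(Y_0\,\delta\mathcal G)=0$
for all variations. Varying $\mu$ gives $\tr Y_0=0$. Put
$Y(x)=\mu FY_0F^{-1}$. This matrix is periodic and solves $Y_x=[M,Y]$,
so it lies in $H^{s+1}$. Since
\[
\delta\Theta=-\Big(\int_0^1F^{-1}\delta Q\,F\,dx\Big)\Theta,
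\]
we have $\Re\int\tr(Y\delta Q)\,dx=0$ for all $\delta Q$. Thus the
off-diagonal blocks of $Y$ form a Hermitian matrix, and $W=Y-Y^\dagger$
is block-diagonal. It satisfies
\[
W_x=-2\Im z\,[J,Y]+[Q,W].
\]
The right-hand side is off-diagonal. So $W$ is constant, and
$[Q,W]=2\Im z\,[J,Y]$ lies in $H^{s+1}$. As $\q\notin\mathcal N$, the
matrix $W$ is scalar, and then $Y$ is block-diagonal. Now $Y_x=[Q,Y]$
forces $Y$ to be constant and to commute with $Q$, so $Y$ is scalar too.
This contradicts $Y_0\ne0$ and $\tr Y_0=0$.

The transversal points of $\mathcal G^{-1}(S_k)$ form a manifold whose
projection to $H^s$ is Fredholm. By the Sard--Smale theorem \cite{Sm}
the regular values of this projection are residual. So, for a residual
set of $\q$, the map $\mathcal G(\q,\cdot,\cdot)$ is transversal to all
the $S_k$. It then misses $S_k$ for $k\ge2$, by dimension, and
transversality to $S_1$ means that $df\ne0$ on the curve.
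\end{proof}

The periodic finite-gap solutions belong to the sets $\cT$. Suppose, as
in \cite{EEI}, that $\Theta$ commutes with a polynomial matrix
$\mathcal L(z)=-\mathcal L(\bar z)^\dagger$ whose affine characteristic
curve is non-singular. Its eigenvalue $w$ is a function on $X$ with
$\cO_e[w]=\tO_e$. Since $w\Lambda_e\subset\Lambda_e$, the potential lies
in $\cT$.

Conversely, for any other point of this set $\cT$ the matrix
$\Psi\diag(w(P_j))\Psi^{-1}$ is holomorphic in $\C_+$. As in Lemma
\ref{unique}, it has polynomial growth and its Hermitian part tends to
zero on $\R$. By reflection it is a polynomial. The same applies to the
translates in $x$, which also lie in $\cT$. So all of $\cT$ consists of
finite-gap potentials with the same algebraic curve.

The curve (\ref{curve}) of such a potential may still be singular, and
then $\Iso$ may be larger than $\cT$. We call the curve
\emph{hyperbolic} if $(z,\mu):X\to\C^2$ is an immersion and $h$ takes
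distinct values at distinct points with the same image. A node of a
hyperbolic curve has two preimages $P^\pm$, which we label so that
$h(P^+)>h(P^-)$. We call it \emph{excited} if $\psi_{\q}(P^+)$ and
$\psi_{\q}(P^-)$ are parallel.

\begin{theorem}\label{homoclinic}
If the curve is hyperbolic, then $\q_+$ and $\q_-$ lie in $\cT$ for
every solution in $\Iso$. Thus each such solution lies in $\cT$ or is
homoclinic to it. If the singularities over $\C_+$ are finitely many
nodes, the phase shift is
\begin{equation}\label{shift}
\frac{\alpha(\q_+(t))}{\alpha(\q_-(t))}
=\prod_{\text{\rm excited nodes}}\frac{\alpha_{P^-}}{\alpha_{P^+}} .
\end{equation}
\end{theorem}

\begin{proof}
Let $(\q_\pm(0),\psi^\pm)$ be the points $y_\pm(0)$ from the proof of
Theorem \ref{main}. Their modules $\Lambda_e^\pm$ are invariant under
$z$ and $\mu$, and also under $h_e$ by Lemma \ref{grass}. The pair
$(\mu,h_e)$ separates the points over $e$, and at each of them $z$ or
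$\mu$ is a local coordinate. So these three elements generate
$\mathcal A_e$, and $\Lambda_e^\pm$ is an ideal. Write
$\psi^\pm=b_\pm\psi_{\q_\pm(0)}$ with scalar multiplicative functions
$b_\pm$. The modules of $\psi_{\q_\pm(0)}$ are
$b_\pm^{-1}\Lambda_e^\pm$. They are ideals as well, so $\q_\pm(0)\in\cT$.

At a node the local summand of $\Lambda_e(0)$ contains an element that
is a unit on both branches. It therefore contains all germs that vanish
at both $P^+$ and $P^-$. It is full unless the node is excited. In that
case it is given by one condition $v(P^+)=c\,v(P^-)$ with $c\neq0$. By
(\ref{linear}),
\[
c(t)=c(0)\,\ee^{-t(\Omega(P^+)-\Omega(P^-))}.
\]
As $t\to\pm\infty$ the condition becomes $v(P^\pm)=0$. Thus $b_\pm$ has
simple zeros at the points $P^\pm$ of the excited nodes, and no other
zeros. Lemma \ref{pl}, with (\ref{green}) and (\ref{had}), gives
$|b_\pm|=\prod|b_{P^\pm}|$. Both $\psi^+$ and $\psi^-$ have the
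character $\alpha(\q(0))$, and (\ref{shift}) follows.
\end{proof}

\section{Example: solutions isospectral to a plane wave}

All the objects above are elementary for the plane wave
\begin{equation}\label{pw}
q_j=a_j\exp\{\ii k_jx+\ii(2|\boldsymbol a|^2-k_j^2)t\},
\end{equation}
where $a_j\ne0$ and the $k_j\in2\pi\Z$ are distinct. The system
(\ref{lax}) has the solutions
\[
\phi_0=\ee^{\ii(z-\lambda)x+\Omega t},\qquad
\phi_j=-\frac{\ii\bar q_j}{\lambda+k_j}\,\phi_0,
\]
with
\begin{equation}\label{pwcurve}
2z=\lambda-\sum_{j=1}^n\frac{|a_j|^2}{\lambda+k_j},\qquad
\mu=\ee^{\ii\lambda},\qquad
\Omega=2\ii z^2-\ii\lambda^2+2\ii|\boldsymbol a|^2 .
\end{equation}
So $X$ is the half-plane $\Im\lambda>0$ and $\Gamma^*$ is trivial. The
wave moves by rotations in $U(n)$, which do not change $|\psi_{\q}|$.
Hence $\Omega$ is the integral of Theorem \ref{omega}.

After multiplication by $\prod_j(\lambda+k_j)$ the components of the
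eigenvector form a basis of the polynomials of degree at most $n$ in
$\lambda$. So all modules are full. By Theorem \ref{torus}, $\cT$ is the
$U(n)$-orbit of (\ref{pw}).

Since $d\mu\ne0$, the map $(z,\mu)$ is an immersion. Two distinct points
have the same image exactly when they are $\lambda$ and $\lambda+\kappa$,
with $0\ne\kappa\in2\pi\Z$ and
\[
1+\sum_{j=1}^n\frac{|a_j|^2}{(\lambda+k_j)(\lambda+\kappa+k_j)}=0 .
\]
At such a pair $h(\lambda+\kappa)-h(\lambda)=2\kappa\Im\lambda\ne0$. For
$n=1$ this is the familiar rate $\kappa\sqrt{4|a|^2-\kappa^2}$ of the
modulational instability. The curve is thus always hyperbolic, even when
more than two branches meet.

Theorem \ref{homoclinic} now applies. \emph{Every $L^2$ solution with
the same spectral curve as the plane wave (\ref{pw}) converges, as
$t\to\pm\infty$, to that plane wave multiplied by a constant matrix
$u_\pm\in U(n)$.}

\section{Summary}

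The asymptotic states of a periodic solution are found as follows.
\begin{itemize}
\item Compute $\Theta(z)$ from the initial datum and form the surface
$X$ over the upper half-plane.
\item Normalize the eigenvector as in Lemma \ref{exist}, and read off
$\alpha$, $\Lambda_e$ and $\Psi(\infty)$.
\item Evolve these data by the linear formulae (\ref{linear}).
\item Replace each $\Lambda_e$ by its leading part $\Lambda_e^\pm$ from
Lemma \ref{grass}. The resulting data are those of $\q_\pm$.
\end{itemize}

The method gives no rate of convergence. It also does not cover all
non-analytic data for which $G$ has a multiple eigenvalue. For smooth
data the Appendix shows that Theorem \ref{main}(a) applies unless
$\Delta(\ii y)$ decays faster than every power of $y$. Theorem
\ref{main}(b) applies to all data in $L^2$ unless the decay is
exponential. We make no assertion in this last case.

\section{Appendix}

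We prove statements (ii) and (iii) of Theorem \ref{criteria}.

\begin{lemma}\label{test}
Suppose that, for some $c\ne0$, some integer $m\ge0$ and some
$0<\delta<1$,
\begin{equation}\label{das}
\Delta(z)=cz^{-m}(1-\ee^{2\ii z})^{2n}\big(1+O(|z|^{-\delta})\big)
\end{equation}
as $z\to\infty$ along $\ii\R_+$ and along $\R\setminus\mathcal E$, where
$\mathcal E\cap[-R,R]$ has measure $O(R^{1-\delta})$. Then the curve is
regular at infinity.
\end{lemma}

\begin{proof}
The function $\Delta_0=c(z+\ii)^{-m}(1-\ee^{2\ii z})^{2n}$ is outer. Put
$\ell=\log|\Delta/\Delta_0|$. By (\ref{fact}),
\[
ay-\log|\beta(\ii y)|
=\frac1\pi\int_\R\frac{y\,\ell(x)}{x^2+y^2}\,dx-\ell(\ii y).
\]
We have $\ell(x)\le C|x|^{-\delta}$ for large $x\notin\mathcal E$, and
$\ell(x)\le C\log(2+|x|)-C\log|\sin x|$ everywhere. By the
Cauchy--Schwarz inequality
$\int_{-R}^R\max(\ell,0)\,dx=O(R^{1-\delta/3})$. So the right-hand side
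is at most $Cy^{-\delta/3}$. Both terms on the left are non-negative,
and the lemma follows.
\end{proof}

Let $\Im z\ge0$, $z\notin\pi\Z$, and put
$\varkappa=|1-\ee^{2\ii z}|^{-1}\ge1/2$. The formula
\[
(\cR v)(x)=\frac{1}{\ee^{2\ii z}-1}\int_0^1\ee^{2\ii z\tau}v(x+\tau)\,d\tau
\]
shows that $\cR$ has norm at most $\varkappa$ from $L^1$ to $L^\infty$.
Let $r^0$ be periodic and solve (\ref{ric}) up to an error
\[
\epsilon=r^0_x+2\ii zr^0-\q^T-(r^0\qb)r^0 .
\]
If $\varkappa\|r^0\|_{L^\infty}$ and $\varkappa^2\|\epsilon\|_{L^1}$ are
small enough, the contraction principle gives an exact periodic solution
with
\begin{equation}\label{newton}
\|r-r^0\|_{L^\infty}\le2\varkappa\|\epsilon\|_{L^1}.
\end{equation}
Write $\disc$ for the discriminant of the characteristic polynomial. If
$\Xi=1+O(|z|^{-1})$ and $\varkappa=o(|z|)$, then (\ref{mus}) gives
\begin{equation}\label{dxi}
\Delta=(1-\ee^{2\ii z})^{2n}\big(1+O(\varkappa/|z|)\big)\disc\Xi .
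\end{equation}

\begin{proof}[Proof of Theorem \ref{criteria}(ii)]
We may assume that $s\le1/4$. Let $\hat{\q}_k$ be the Fourier
coefficients of $\q$, and put
\[
\rho(z)=\sum_k\frac{|\hat{\q}_k|}{1+|z+\pi k|},\qquad
\theta(z)=|z|\rho(z)^2+\sum_k\frac{|k|\,|\hat{\q}_k|^2}{1+|z+\pi k|}.
\]
Let $R\le|z|\le2R$. For real $z$ and $\pi|k|\notin[R/2,4R]$ we have
$|z+\pi k|\ge c(R+|k|)$. For imaginary $z$ this holds for all $k$. Such
terms contribute $O(R^{-1/2-s})$ to $\rho$ and $O(R^{-2s})$ to the last
sum. The remaining part of the last sum has mean value $O(R^{-2s}\log R)$
over real $z$ with $R\le|z|\le2R$. By the Cauchy--Schwarz inequality it
bounds the remaining part of $|z|\rho^2$, up to a factor $C\log R$.

Thus $\theta(\ii y)=O(y^{-2s})$, and the mean value of $\theta$ over
real $z$ with $R\le|z|\le2R$ is $O(R^{-2s}\log^2R)$. By Chebyshev's
inequality the estimates
\[
\theta\le|z|^{-s},\qquad \varkappa\le|z|^{s/6}
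\]
hold for large $z$ in $\ii\R_+$ and in $\R\setminus\mathcal E$, where
$\mathcal E$ is as in Lemma \ref{test} with $\delta=s/6$.

For these $z$ take $r^0=\cR\q^T$. Since
$|z+\pi k|^{-1}\le C\varkappa(1+|z+\pi k|)^{-1}$, we have
$\|r^0\|_{L^\infty}\le C\varkappa\rho$ and
$\|\epsilon\|_{L^1}\le C\varkappa^2\rho^2$. As $\rho\le|z|^{-1/2}$,
(\ref{newton}) applies, and
\[
\Xi=1-\sum_k\frac{\overline{\hat{\q}_k}\,\hat{\q}_k^T}{2\ii(z+\pi k)}
+O(\varkappa^3\rho^2)
=1-\frac{G+O(\varkappa^3\theta)}{2\ii z}.
\]
Hence $\disc\Xi=(2\ii z)^{-n(n-1)}(\disc G+O(|z|^{-s/2}))$. Now
(\ref{dxi}) gives (\ref{das}).
\end{proof}

The idea behind (iii) is that, for an analytic potential, the expansion
at infinity determines the function. For Lax operators whose leading
coefficient has distinct eigenvalues, compare \cite[Appendix A]{Sch}.

\begin{proof}[Proof of Theorem \ref{criteria}(iii)]
For smooth $\q$, equation (\ref{ric}) has the formal solution
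$\sum_{k\ge1}r_k(2\ii z)^{-k}$, where
\begin{equation}\label{rec}
r_1=\q^T,\qquad r_{k+1}=-\partial_xr_k+\sum_{j+l=k}(r_j\qb)\,r_l .
\end{equation}
Its truncation $r^{[K]}$ after $K$ terms has the error
\[
\epsilon_K=-\frac{r_{K+1}}{(2\ii z)^K}
-\sum_{j,l\le K<j+l}\frac{(r_j\qb)\,r_l}{(2\ii z)^{j+l}} .
\]
Let $D_K(z)$ be the discriminant of the monodromy matrix of
$\eta_x=-\qb\,r^{[K]}\eta$. It is an entire function of $1/z$. Its
Taylor coefficients up to order $K$ do not change when $K$ is increased,
so they define a formal series $\widehat D$.

Suppose first that $\widehat D=cz^{-m}+\cdots$ with $c\ne0$. Take
$r^0=r^{[m+1]}$ and let $\varkappa\le|z|^{1/4}$. Then (\ref{newton})
gives $\disc\Xi=cz^{-m}(1+O(\varkappa/|z|))$. By (\ref{dxi}), Lemma
\ref{test} applies with $\delta=1/4$. This step uses only smoothness. If
instead $\widehat D=0$, the same estimates show that $\Delta(\ii y)$
decays faster than every power of $y$.

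It remains to exclude $\widehat D=0$ for analytic $\q$. Extend $\q$ and
$\qb$ to bounded holomorphic functions on a strip
$|\Im x|<\omega\le1$, and put
\[
c_k=\sup\,(\omega-|\Im x|)^k|r_k(x)| .
\]
Cauchy's estimate and (\ref{rec}) give
\[
c_{k+1}\le\ee(k+1)c_k+C\sum_{j+l=k}c_jc_l .
\]
Since $\sum_{j+l=k}j!\,l!\le(k+1)!$, induction gives
$\|r_k\|_{L^\infty}\le C_0^kk!$ for some $C_0$. Therefore, for
$|z|\ge2C_0K$,
\[
\|r^{[K]}\|_{L^\infty}\le C/|z|,\qquad
\|\epsilon_K\|_{L^\infty}\le C2^{-K},\qquad |D_K(z)|\le C,
\]
with constants independent of $K$.

If $\widehat D=0$, then $D_K$ vanishes at infinity to order at least
$K$. Schwarz's lemma gives $|D_K|\le C2^{-K}$ for $|z|\ge4C_0K$. On the
line $\Im z=1$, where $\varkappa$ is bounded, take
$K=\lfloor|z|/(4C_0)\rfloor$. By (\ref{newton}) and (\ref{dxi}),
\[
|\Delta(x+\ii)|\le C\ee^{-c|x|},\qquad x\in\R,
\]
with $c>0$. Then $\int_\R(1+x^2)^{-1}\log|\Delta(x+\ii)|\,dx=-\infty$.
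Since $\Delta$ is bounded in $\C_+$, it vanishes identically. This
contradicts Lemma \ref{connected}.
\end{proof}

\end{document}
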